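\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Taut}{Taut}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}

\title[Line bundles on Hurwitz spaces]
{Line bundles on Hurwitz spaces and unramified cohomology of degree three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bogomolov and Kulikov showed that the components of a Hurwitz space
of $G$-coverings with many branch points of each type are counted by
the unramified Brauer group of the field of invariants of $G$. We
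determine the integral Picard group of these components for coverings
of the line, for every finite group and every set of local
monodromies. Its quotient by the tautological line bundles is a
generalization of the next obstruction to Noether's problem, the
unramified cohomology of degree three. We compute this quotient for
all equipments of the symmetric and alternating groups of large degree.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(G,O)$ be an {\it equipped finite group}: $G$ is finite, and
$O=C_1\cup\dots\cup C_m\subset G\setminus\{1\}$ is a generating union
of conjugacy classes. The braid group on $n$ strands acts on the words
$x=(a_1,\dots,a_n)\in O^n$. Its generator $\sigma_j$ replaces two
adjacent letters $(a,b)$ by $(b,b^{-1}ab)$. The {\it type} of $x$ is
$\tau=(\tau_1,\dots,\tau_m)$, where $\tau_i$ is the number of letters
in $C_i$. Suppose that the letters of $x$ generate $G$. The stabilizer
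$\Gamma_x$ defines a connected unramified covering $H$ of the
configuration space of $n$ points in $\C$. This smooth variety is a
component of the Hurwitz space of $G$-coverings of the line marked at
infinity. We call it a {\it Hurwitz component} of type $\tau$.

When all $\tau_i$ are large, the number of components with given type
and given monodromy at infinity is either zero or the {\it ambiguity
index} $a_{(G,O)}$ (\cite{Ku}; see also \cite{FV}, \cite{Wo}).
Bogomolov and Kulikov \cite{BK} computed this index as follows. For
$g\in G$ with centralizer $Z(g)$, the homomorphism
$\Z\times Z(g)\to G$, $(k,h)\mapsto g^kh$, gives maps
$$H_j(Z(g),\Z)\to H_{j+1}(G,\Z),\qquad y\mapsto g\times y.$$
Then $a_{(G,O)}$ is the index in $H_2(G,\Z)$ of the subgroup generated
by the classes $g\times y$ with $g\in O$. In particular,
$a_{(G,G\setminus\{1\})}$ is the order of the Bogomolov multiplier
$B_0(G)$.

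Let $W$ be a faithful representation of $G$, and write $H^i_{nr}(G)$
for the unramified cohomology of $\C(W)^G$ with coefficients in
$\Q/\Z$ \cite{CTO}. For $i>0$ these groups vanish if the field is
stably rational. One has $H^2_{nr}(G)=B_0(G)$ \cite{Bo}, so the first
obstruction to Noether's problem can be read from Hurwitz spaces.
Peyre \cite{Pe2} found groups with $B_0(G)=0$ and $H^3_{nr}(G)\neq0$.
We show that this second obstruction can also be read from Hurwitz
spaces, namely from their Picard groups.

For simple coverings, the Picard rank conjecture says that the
rational Picard group vanishes. It was proved for many branch points
by Landesman and Levy \cite{LL}, and in general by Wen \cite{We}. The
paper \cite{LL} also treats other groups $G$, after inverting finitely
many primes. The integral Picard group is known for simple coverings
of degree at most five (\cite{AV}, \cite{BV}, \cite{CL}), where the
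coverings have explicit equations. The groups studied below are killed
by a power of $|G|$, so they disappear when $|G|$ is inverted.

Let $q:Y\to\PP^1\times H$ be the universal $G$-covering and
$p:\PP^1\times H\to H$ the projection. Fix $g_i\in C_i$ and put
$Z_i=Z(g_i)$. Let $D_i\subset\C\times H$ be the part of the branch
divisor with local monodromy in $C_i$. Let $R_i\subset Y$ be the locus
over $D_i$ where the local monodromy equals $g_i$, and $\mathcal N_i$
its normal bundle. Thus $D_i=R_i/Z_i$. There are two standard
constructions of line bundles on $H$.
\begin{itemize}
\item[($a$)] For a representation $V$ of $G$, put
$E_V=(q_*\mathcal O_Y\otimes V)^G$ and take $\det Rp_*E_V(l)$,
$l\in\Z$.
\item[($b$)] For a character $\chi$ of $Z_i$, choose $k$ so that $g_i$
acts trivially on $\mathcal N_i^k\otimes\chi$. Descend this bundle to
$D_i$, twist it by $\mathcal O(l)$, and take the norm to $H$.
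\end{itemize}
If $a_{(G,O)}=1$, we call the subgroup $\Taut(H)\subset\Pic(H)$
generated by these bundles {\it tautological}. In general there is a
finite central extension $G_1\to G$, with an equipment $O_1$ mapped
bijectively onto $O$, such that $a_{(G_1,O_1)}=1$. We call $(G_1,O_1)$
an {\it unambiguous quasi-cover}. It has the same Hurwitz components
as $(G,O)$, and we define $\Taut(H)$ by means of $G_1$. The result
does not depend on the choice of $G_1$ (Lemma \ref{cover}).

We identify $H^4(G,\Z)=H^3(G,\Q/\Z)=\Hom(H_3(G,\Z),\Q/\Z)$. Let
$N_{(G,O)}$ be the subgroup of classes which vanish on $g\times y$ for
all $g\in O$ and $y\in H_2(Z(g),\Z)$. It contains the subgroup
$\Ch(G)$ generated by the second Chern classes of representations. Put
$$B^3_{(G,O)}=N_{(G,O)}/\Ch(G).$$
Our main result is the following.

\begin{thm}\label{main}
Let $(G,O)$ be an equipped finite group and $(G_1,O_1)$ an unambiguous
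quasi-cover. There is a number $T$ such that for every Hurwitz
component $H$ with all $\tau_i\geq T$ the group $\Pic(H)$ is finite and
$$\Pic(H)/\Taut(H)\simeq B^3_{(G_1,O_1)}\supseteq H^3_{nr}(G_1).$$
If $O=G\setminus\{1\}$, then $\Pic(H)/\Taut(H)\simeq H^3_{nr}(G_1)$.
\end{thm}

\begin{cor}\label{cor1}
Let $B_0(G)=0$ and $O=G\setminus\{1\}$, and let all $\tau_i$ be large.
Then every line bundle on $H$ is tautological if and only if
$H^3_{nr}(G)=0$. In particular, this is so if $\C(W)^G$ is stably
rational.
\end{cor}

We also determine the whole group $\Pic(H)$, and with it the
abelianization of $\Gamma_x$ (Theorem \ref{pic}). When $a_{(G,O)}=1$,
the same description of the non-tautological bundles holds for
unmarked coverings of $\PP^1$ (Theorem \ref{stack}). For the symmetric
and alternating groups of large degree the quotient $\Pic(H)/\Taut(H)$
has order at most two, and Theorems \ref{alt} and \ref{sym} give its
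order for every equipment. We treat only coverings of the line, and we
do not estimate $T$.

The proof relies on the stability theorems of Landesman and Levy
\cite{LL}, on the classification of coloured links by Fenn, Rourke and
Sanderson \cite{FRS}, and on the description of $H^3_{nr}(G)$ by
Saltman \cite{Sa} and Peyre (\cite{Pe1}, \cite{Pe2}). The classifying
space used below is a framed version of Brand's \cite{Br}. The idea of
comparing Hurwitz spaces with its double loop space is due to
Ellenberg, Venkatesh and Westerland \cite{EVW}; see also \cite{Bi},
and \cite{No1}, \cite{No2} for related work on rack spaces. We give a
direct proof of the case that we need. Line bundles attached to
classes in $H^4(G,\Z)$ go back to Dijkgraaf--Witten theory \cite{FQ},
and related abelian coverings of Hurwitz spaces are used in \cite{SW}.

In Section \ref{sec1} we compute the first homology of $H$, and in
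Section \ref{sec2} its Picard group. Section \ref{sec3} completes the
proof of Theorem \ref{main}. Section \ref{sec4} deals with symmetric
and alternating groups, and Section \ref{sec5} contains further
examples.

All varieties are complex. Homology and cohomology have integer
coefficients unless others are indicated.

\section{The classifying space and its properties}\label{sec1}

\subsection{The stable range}
Let $\widetilde G$ be the $C$-group of $(G,O)$. It has generators
$y_a$, $a\in O$, and relations $y_ay_b=y_by_{b^{-1}ab}$. Its
abelianization is the type map $\widetilde G\to\Z^m$, and its
commutator subgroup is finite. By definition, $a_{(G,O)}$ is the order
of $\ker\beta\cap[\widetilde G,\widetilde G]$, where
$\beta:\widetilde G\to G$ sends $y_a$ to $a$. For a word
$x=(a_1,\dots,a_n)$ put $[x]=y_{a_1}\cdots y_{a_n}$. Let $\Conf_\tau$
be the configuration space of points in $\C$ with $\tau_i$ points of
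colour $i$.

We use the following known results. Part ($i$) is the Conway--Parker
theorem in the form \cite[Theorem 3.1]{Wo}. Parts ($ii$) and ($iii$)
are \cite[Theorems 1.4.1 and 1.4.2]{LL}.

\begin{thm}\label{known}
There is a number $T$ with the following properties. Call
$g\in\widetilde G$ {\rm large} if its type $\tau$ has all
$\tau_i\geq T$. Then, for large $g$:
\begin{itemize}
\item[($i$)] the generating words $x$ with $[x]=g$ form exactly one
braid orbit, and so define one Hurwitz component $H_g$;
\item[($ii$)] appending a letter $a$ induces an isomorphism
$H_1(H_g)\to H_1(H_{gy_a})$;
\item[($iii$)] the map $H^j(\Conf_\tau,\Q)\to H^j(H_g,\Q)$ is an
isomorphism for $j\leq2$.
\end{itemize}
\end{thm}

From now on $H=H_{[x]}$, where $x$ is a generating word and $[x]$ is
large.

\subsection{The space $X$}
The homomorphism $\Z\times Z_i\to G$ induces a map
$\varphi_i:S^1\times BZ_i\to BG$. Attach the spaces $D^2\times BZ_i$
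to $BG$ along these maps, and call the result $X=X_{(G,O)}$.

This space classifies framed branched coverings. Let $D$ be a closed
submanifold of codimension two in a manifold $M$, with a framing of
its normal bundle. Consider a principal $G$-bundle on $M\setminus D$
whose monodromies around $D$ lie in $O$. Push $D$ off itself along the
first framing vector. Over the resulting copy of $D$, the points of
the bundle at which the meridian has monodromy $g_i$ form a principal
$Z_i$-bundle on the components of class $C_i$. These bundles define a
map $M\to X$. Conversely, every map $M\to X$ is homotopic to one of
this form: make it transverse to the subspaces $\{0\}\times BZ_i$.
The same holds relative to the boundary.

\begin{lem}\label{hom}
The space $X$ is simply connected, and $H_k(X)$ is finite for
$k\geq3$. The image of $H^4(X)$ in $H^4(G)$ is $N_{(G,O)}$, and it
contains $\Ch(G)$. If $a_{(G,O)}=1$, then $H_2(X)\simeq\Z^m$ and there
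is an exact sequence
\begin{equation}\label{seq}
0\to H^3(G)\to\bigoplus_i\Hom(Z_i,\C^*)
\xrightarrow{\ \sum\delta_i\ }H^4(X)\to N_{(G,O)}\to0 .
\end{equation}
\end{lem}

\proof By van Kampen's theorem, $\pi_1(X)$ is the quotient of $G$ by
the normal closure of the $g_i$, which is trivial. We have
$H_k(X,BG)=\bigoplus_iH_{k-2}(Z_i)$, and the boundary map to
$H_{k-1}(G)$ is $y\mapsto g_i\times y$. This gives the finiteness. It
also shows that the coboundary $H^4(G)\to\bigoplus_iH^3(Z_i)$, which
is dual to $\bigoplus_iH_2(Z_i)\to H_3(G)$, has kernel $N_{(G,O)}$.

Let $V$ be a representation of $G$, regarded as a vector bundle on
$BG$. Then $\varphi_i^*V=\bigoplus_\theta L_\theta\otimes V_\theta$.
Here the $V_\theta$ are the eigenspaces of $g_i$, and $L_\theta$ is a
flat line bundle on $S^1$ which is trivialized by multiplying a flat
section by $z^\theta$, $0\leq\theta<1$. These trivializations extend
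$V$ to a bundle $\mathcal E_V$ on $X$. Hence $c_2(V)\in N_{(G,O)}$.

If $a_{(G,O)}=1$, then $\bigoplus_iH_1(Z_i)\to H_2(G)$ is onto by
\cite{BK}. So $H_2(X)$ is a subgroup of finite index in
$H_2(X,BG)=\Z^m$, and $H^3(X)=0$. Now (\ref{seq}) is the cohomology
sequence of the pair $(X,BG)$. \qed

\begin{lem}\label{trans}
Let $a_{(G,O)}=1$. Let $\Omega$ be a component of $\Omega^2X$ and
$ev:S^2\times\Omega\to X$ the evaluation map. The homomorphism
$$H^4(X)\to H^2(\Omega),\qquad u\mapsto ev^*u/[S^2],$$
has image $H^2(\Omega)_{tors}$. Its kernel is the subgroup
$H^2(X)\cdot H^2(X)$ generated by products.
\end{lem}

\proof Adding a fixed element of $\Omega^2X$ does not change the
slant product in positive degrees. So we may take for $\Omega$ the
component of the constant map. Then $\Omega\simeq\Omega^2X'$, where
$X'$ is the $2$-connected cover of $X$.

Consider the spectral sequence of the fibration
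$X'\to X\to K(\Z^m,2)$. Its only terms of total degree four are
$E^{4,0}$ and $E^{0,4}$. Hence the kernel of $H^4(X)\to H^4(X')$ is
$H^2(X)\cdot H^2(X)$. The only differential which can be non-zero on
$E^{0,4}$ takes values in the torsion-free group
$\Z^m\otimes H^3(X')$. So the image of $H^4(X)$ contains
$H^4(X')_{tors}$. It is equal to this subgroup because $H^4(X)$ is
finite.

Finally, the map $H_1(\Omega^2X')\to H_3(X')$,
$\gamma\mapsto ev_*([S^2]\times\gamma)$, is the Hurewicz isomorphism.
Applying $\Ext(-,\Z)$, we see that the slant product maps
$H^4(X')_{tors}$ isomorphically onto $H^2(\Omega)_{tors}$. \qed

\subsection{The first homology of a Hurwitz component}
The vector field $\partial/\partial z$ frames the branch divisor in
$\C\times H$, so the universal covering gives a map $\C\times H\to X$.
Choose a continuous function $r$ on $H$ larger than the absolute
values of all branch points. Over the region $|z|\geq r$ the marked
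covering is pulled back from the circle by $\arg z$. We may therefore
assume that on $|z|=r$ our map is a loop in $BG$ which does not depend
on the point of $H$. Fill this loop by a fixed disc in $X$. We obtain
a map and its adjoint,
$$f:\PP^1\times H\to X,\qquad F:H\to\Omega\subset\Omega^2X.$$

\begin{prop}\label{H1}
The map $F_*:H_1(H)\to H_1(\Omega)=\pi_3(X)$ is an isomorphism.
\end{prop}

\proof A {\it coloured link} is a framed link in $\mathbb R^3$ with a
homomorphism from the fundamental group of its complement to $G$
which sends the meridians to $O$. By transversality, $\pi_3(X)$ is the
cobordism group of coloured links. The image under $F_*$ of a braid
$\gamma\in\Gamma_x$ is the class of its closure, coloured by $x$ and
given the blackboard framing. This class does not change under
conjugation of the braid or when trivial strands are appended.

{\it Step 1: the stable group.} For large $g$ put $L_g=H_1(H_g)$. It
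is canonically the abelianization of $\Gamma_w$ for any generating
word $w$ with $[w]=g$. Appending a word $u$ gives an isomorphism
$s_u:L_g\to L_{g[u]}$, by Theorem \ref{known}($ii$).

This isomorphism depends only on $[u]$. Indeed, let $[u]=[u']$, and
let $v$ be a generating word with $[v]$ large. Then $uv$ and $u'v$ lie
in one braid orbit. Braids on the appended strands commute with braids
on the old ones, so $s_{uv}=s_{u'v}$, and hence $s_u=s_{u'}$.

Any two large elements have a common multiple $g[u]=g'[u']$, by
Theorem \ref{known}($i$). So all the groups $L_g$ are identified with
their direct limit $L$, and $F_*$ is the closure map $L\to\pi_3(X)$.

{\it Step 2: surjectivity.} By Alexander's theorem, a coloured link is
isotopic to a closed braid. After positive and negative Markov
stabilizations, its framing is the blackboard framing. After appending
trivial strands, its colours form a generating word with large
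product. So the link comes from $L$.

{\it Step 3: the rack space.} Let $\widetilde R$ be the universal
cover of the rack space of $O$ \cite{FRS}. It has one $k$-cube
$(g;a_1,\dots,a_k)$ for each $g\in\widetilde G$ and each word of
length $k$. The edge $(g;a)$ joins $g$ to $gy_a$, so a word $u$
defines an edge path from any vertex $g$. A generator
$\sigma_j^{\pm1}$ pushes this path across one square. Thus a braid
word $\gamma$ applied to $u$ sweeps out a $2$-chain $c(g,u,\gamma)$.
The boundary of the $3$-cube $(g;u)$ is
\begin{equation}\label{cube}
\pm\bigl(c(g,u,\sigma_1\sigma_2\sigma_1)
-c(g,u,\sigma_2\sigma_1\sigma_2)\bigr).
\end{equation}
By \cite[Theorem 3.11]{FRS}, the group
$\pi_2(\widetilde R)=H_2(\widetilde R)$ is also the cobordism group of
coloured links, a diagram corresponding to the signed sum of the
squares of its crossings. So if $\gamma\in\Gamma_x$ and
$F_*(\gamma)=0$, then $c(1,x,\gamma)$ is a boundary. Translate a
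bounding chain by an element $g$ of sufficiently large type. We find
that $c(g,x,\gamma)$ bounds a combination of $3$-cubes whose initial
vertices are all large.

{\it Step 4: injectivity.} We construct an $L$-valued $2$-cochain
which vanishes on these boundaries and recovers the class of $\gamma$.
Braids are composed from left to right, and $\otimes$ denotes
juxtaposition.

For each large $g$ choose a generating word $w_g$ with $[w_g]=g$. For
each $a\in O$ choose a braid $\pi(g;a)$ taking $w_ga$ to $w_{gy_a}$.
Applying these braids one letter at a time, we get a braid $\pi(g;u)$
taking $w_gu$ to $w_{g[u]}$. If a braid $\gamma$ takes $u$ to $u'$,
let $\vartheta(g,u,\gamma)\in L$ be the class of
$$\pi(g;u)^{-1}\,(1\otimes\gamma)\,\pi(g;u')\in\Gamma_{w_{g[u]}}.$$
It is additive under composition of braids.

Let $u=u_1abu_2$, and let $\sigma_j$ act on the letters $a,b$. Then
$$\vartheta(g,u,\sigma_j)=\vartheta(g[u_1],ab,\sigma_1).$$
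Indeed, $\pi(g;u_1)\otimes1$ commutes with $1\otimes\sigma_j$, and the
effect of $u_2$ is to append trivial strands and to conjugate.
Therefore $\vartheta(g,u,\gamma)$ is the value on $c(g,u,\gamma)$ of
the cochain $(g';a,b)\mapsto\vartheta(g',ab,\sigma_1)$. By the braid
relation, this cochain vanishes on (\ref{cube}) for all large $g$.

Now let $F_*(\gamma)=0$. By Step 3, $\vartheta(g,x,\gamma)=0$ for some
large $g$. In other words, $1\otimes\gamma\in\Gamma_{w_gx}$ has class
zero in $L$. Moving the block $x$ to the left across $w_g$ does not
change its letters, and it conjugates $1\otimes\gamma$ to
$\gamma\otimes1$. So $\gamma$ has class zero in $L$. \qed

\section{The Picard group of a Hurwitz component}\label{sec2}

In this section $a_{(G,O)}=1$. Define
$$t:H^4(X)\to H^2(H),\qquad t(u)=f^*u/[\PP^1].$$

\begin{thm}\label{pic}
The first Chern class identifies $\Pic(H)$ with $H^2(H)_{tors}$, and
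$t$ induces isomorphisms
$$\Pic(H)\simeq H^4(X)/H^2(X)\cdot H^2(X),\qquad
\Pic(H)/\Taut(H)\simeq B^3_{(G,O)}.$$
The abelianization of $\Gamma_x$ is
$\Z^{m(m+1)/2}\oplus\Hom(\Pic(H),\Q/\Z)$.
\end{thm}

We need two lemmas.

\begin{lem}\label{tors}
The map $c_1:\Pic(H)\to H^2(H)$ is injective, with image
$H^2(H)_{tors}$.
\end{lem}

\proof The space $\Conf_\tau$ is a finite quotient of the complement
of a hyperplane arrangement, so $H^j(\Conf_\tau,\Q)$ is pure of weight
$2j$. By Theorem \ref{known}($iii$), the same holds for $H^j(H,\Q)$
when $j\leq2$. Let $\overline H$ be a smooth projective
compactification of $H$. It follows that $H^1(\overline H,\Q)=0$ and
that $H^2(\overline H,\Q)\to H^2(H,\Q)$ is zero.

Line bundles on $H$ extend to $\overline H$, so their Chern classes
are torsion. The group $\Pic(\overline H)$ embeds in
$H^2(\overline H)$, and the kernel of $H^2(\overline H)\to H^2(H)$ is
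generated by boundary divisors. Hence $c_1$ is injective on $\Pic(H)$.
Every torsion class is the Chern class of a flat line bundle with
finite monodromy, and such a bundle is algebraic. \qed

\begin{lem}\label{chern}
The tautological bundles {\rm($a$)} and {\rm($b$)} have first Chern
classes $-t(c_2(\mathcal E_V))$ and $t(\delta_i\chi)$, respectively.
\end{lem}

\proof Let $e_i$ be the order of $g_i$. The bundle
$\mathcal N_i^{e_i}$ is trivialized by $\partial/\partial z$. The
$e_i$-th roots of this section form the principal $Z_i$-bundle on
$D_i$ which enters the definition of $f$. On its total space
$\mathcal N_i$ has an invariant trivialization. Also, $\mathcal O(1)$
is trivial on $D_i$. So the bundle ($b$) is the norm of the flat
bundle $L_\chi$ on $D_i$ defined by $\chi$. The class
$f^*\delta_i\chi$ is the Gysin image of $c_1(L_\chi)$; the disc at
infinity contributes nothing, since $f$ factors there through a
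two-dimensional disc. Thus $t(\delta_i\chi)$ is the transfer of
$c_1(L_\chi)$ to $H$, which is the Chern class of the norm.

For ($a$), put $b=[\mathcal O(1)]-1$ and $h=c_1(\mathcal O(1))$. In
$K_0(\PP^1\times H)$ write $[E_V]=\xi_0+b\xi$, with
$\xi_0,\xi\in K_0(H)$. The class $\xi_0$ is the restriction of $E_V$
to $\{\infty\}\times H$. It is topologically trivial because of the
marking. We have $[Rp_*E_V(l)]=(l+1)\xi_0+\xi$, so the bundle ($a$)
has Chern class $c_1(\xi)$. Since $h^2=0$, the splitting principle
gives
\begin{equation}\label{c2}
c_2(b\xi)=-h\,c_1(\xi).
\end{equation}

Near a branch point $z_j$, the bundle $E_V$ is generated by the
products of flat eigensections with $(z-z_j)^\theta$,
$0\leq\theta<1$. This is the gluing which defines $\mathcal E_V$.
So $E_V$ and $f^*\mathcal E_V$ are topologically isomorphic over
$|z|\leq r$. Both are extended over the disc at infinity by clutching
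data which do not depend on the point of $H$. Hence their classes in
topological $K$-theory differ by an integer multiple of $b$. This
changes $\xi$ by an integer, and (\ref{c2}) gives
$t(c_2(\mathcal E_V))=-c_1(\xi)$. \qed

\medskip
\noindent{\it Proof of Theorem \ref{pic}.} By Proposition \ref{H1},
$F^*$ maps $H^2(\Omega)_{tors}=\Ext(H_1(\Omega),\Z)$ isomorphically
onto $H^2(H)_{tors}$. The formula for $\Pic(H)$ now follows from
Lemmas \ref{trans} and \ref{tors}.

Let $S\subset H^4(X)$ be the preimage of $\Ch(G)$. By (\ref{seq}), it
is generated by the classes $\delta_i\chi$ and $c_2(\mathcal E_V)$. So
$t(S)=\Taut(H)$, by Lemma \ref{chern}. The group $S$ contains
$\ker t=H^2(X)\cdot H^2(X)$, because
$c_1(\chi)c_1(\chi')=c_2(\chi\oplus\chi')$ for characters of $G$.
Therefore
$$\Pic(H)/\Taut(H)\simeq H^4(X)/S\simeq N_{(G,O)}/\Ch(G).$$

The torsion of $H_1(H)$ is dual to that of $H^2(H)$. The rank of
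$H_1(H)$ is the rank of $H_1(\Conf_\tau)$, which is $m(m+1)/2$. \qed

\begin{cor}\label{perfect}
If $G$ is perfect and $a_{(G,O)}=1$, there is an exact sequence
$$0\to H^2(G,\Q/\Z)\to\bigoplus_i\Hom(Z_i,\C^*)\to\Pic(H)
\to N_{(G,O)}\to0.$$
\end{cor}

\proof Here $H^2(G)=0$, so $H^2(X)$ is generated by the Thom classes
of the subspaces $\{0\}\times BZ_i$. These subspaces are disjoint and
have trivial normal bundles, so all products vanish. Apply
(\ref{seq}). \qed

\section{Proof of Theorem \ref{main}}\label{sec3}

\subsection{Unambiguous quasi-covers}

\begin{lem}\label{cover}
Every equipped finite group $(G,O)$ has an unambiguous quasi-cover
$(G_1,O_1)$. The two equipped groups have the same Hurwitz components,
and $\Taut(H)$ does not depend on the choice of $(G_1,O_1)$.
\end{lem}

\proof The subgroup $\ker\beta\subset\widetilde G$ is central and
finitely generated. For a subgroup $\Lambda$ of finite index in
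$\ker\beta$, equip $G_1=\widetilde G/\Lambda$ with the images of the
$y_a$. This equipment maps bijectively onto $O$, and the $C$-group of
$G_1$ is again $\widetilde G$. Conversely, every finite central
extension with such an equipment arises in this way. Its ambiguity
index is the order of $\Lambda\cap[\widetilde G,\widetilde G]$, which
is the torsion subgroup of $\Lambda$. So the unambiguous quasi-covers
correspond to the torsion-free $\Lambda$, and these exist.

The bijection $O_1\to O$ commutes with the braid action. The lift of a
generating word generates a subgroup which maps onto $G$ and so acts
transitively on each class of $O_1$. If all $\tau_i>0$, this subgroup
is $G_1$. Hence the components are the same.

For the last assertion it suffices to compare
$G_1=\widetilde G/\Lambda$ with $G_1'=\widetilde G/\Lambda'$, where
$\Lambda'\subset\Lambda$. The central subgroup $\Lambda/\Lambda'$
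meets $[G_1',G_1']$ trivially, so its characters extend to $G_1'$.
Thus, up to a twist by a character of $G_1'$, every irreducible
representation of $G_1'$ comes from $G_1$. The same holds for the
characters of the centralizers $Z_i'$. A character of $G_1'$ extends
to a line bundle on $X_{(G_1',O_1')}$, and twisting by it changes the
classes $c_2$ and $\delta_i\chi$ only by products of classes of degree
two. These products are killed by $t$. So the subgroup $t(S)$ in the
proof of Theorem \ref{pic} is the same for $G_1$ and $G_1'$. \qed

\subsection{Unramified cohomology}
We use the following results of Saltman \cite{Sa} and Peyre
(\cite{Pe1}, \cite[Section 4]{Pe2}).

\begin{thm}\label{SP}
The kernel of the inflation map
$$H^3(G,\Q/\Z)\to H^3(\C(W)^G,\Q/\Z)$$
is $\Ch(G)$. Its image contains $H^3_{nr}(G)$. The preimage of
$H^3_{nr}(G)$ is the intersection of the kernels of the residue maps
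$H^3(G,\Q/\Z)\to H^2(Z(g),\Q/\Z)$, $g\in G$.
\end{thm}

The residue at $g$ is defined by pulling back to
$\langle g\rangle\times Z(g)$, taking the component of bidegree
$(1,2)$, and evaluating at $g$. It is therefore dual to
$y\mapsto g\times y$, and Theorem \ref{SP} says that
\begin{equation}\label{nr}
H^3_{nr}(G)=B^3_{(G,G\setminus\{1\})}\subseteq B^3_{(G,O)}
\quad\text{for every }O.
\end{equation}

\begin{lem}\label{all}
If $(G_1,O_1)$ is an unambiguous quasi-cover of $(G,G\setminus\{1\})$,
then $N_{(G_1,O_1)}=N_{(G_1,G_1\setminus\{1\})}$.
\end{lem}

\proof Let $\alpha\in N_{(G_1,O_1)}$. Every element of $G_1$ has the
form $z$ or $zg$, with $z$ central and $g\in O_1$. Since
$a_{(G_1,O_1)}=1$, the group $H_2(G_1)$ is generated by the classes
$g\times y$ with $g\in O_1$ and $y\in H_1(Z(g))$. We have
$z\times(g\times y)=-g\times(z\times y)$, so $\alpha$ vanishes on
$z\times H_2(G_1)$. Next, $Z(zg)=Z(g)$, and
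$(zg)\times y=z\times y+g\times y$ for $y\in H_2(Z(g))$. So $\alpha$
vanishes on these classes too. \qed

\medskip
Theorem \ref{main} follows from Theorem \ref{pic} and (\ref{nr}),
applied to $(G_1,O_1)$, together with Lemmas \ref{cover} and
\ref{all}. If $B_0(G)=0$ and $O=G\setminus\{1\}$, we may take $G_1=G$
by \cite{BK}. This gives Corollary \ref{cor1}. \qed

\subsection{Unmarked coverings}
Let $\mathcal H$ be the stack of connected $G$-coverings of $\PP^1$ of
type $\tau$. Constructions ($a$) and ($b$) make sense on it, with
$D_i\subset\PP^1\times\mathcal H$. They define $\Taut(\mathcal H)$.

\begin{thm}\label{stack}
Let $a_{(G,O)}=1$, let all $\tau_i>T$, and let $\mathcal H$ be
non-empty. Then
$\Pic(\mathcal H)/\Taut(\mathcal H)\simeq B^3_{(G,O)}$.
\end{thm}

\proof An element of $\widetilde G$ is determined by its type and its
image in $G$. So there is exactly one component $H$ of type $\tau$
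with trivial monodromy at infinity. The quotient $[H/G]$ is the open
substack of the smooth stack $\mathcal H$ where $\infty$ is not a
branch point. The restriction map $\Pic(\mathcal H)\to\Pic(H)$ takes
$\Taut(\mathcal H)$ onto $\Taut(H)$. It remains to show that it is
surjective and that its kernel is tautological.

The universal covering and the framing $\partial/\partial z$ are
defined over $[H/G]$. Hence $t$ factors through the equivariant
cohomology group $H^2_G(H)$. The resulting classes are torsion, so
they come from algebraic line bundles on $[H/G]$. These extend to
$\mathcal H$, which proves surjectivity.

The kernel of $\Pic([H/G])\to\Pic(H)$ is $H^1(G,\mathcal O(H)^*)$. The
lattice $\mathcal O(H)^*/\C^*$ embeds in $H^1(H,\Q)$, on which $G$
acts trivially by Theorem \ref{known}($iii$). So this kernel comes
from characters $\chi$ of $G$. The corresponding bundles are the
restrictions of the $E_\chi$ to infinity, that is,
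$\det Rp_*E_\chi\otimes(\det Rp_*E_\chi(-1))^{-1}$.

The complement of $[H/G]$ is the union of the divisors $\Delta_i$ on
which $\infty$ is a branch point of class $C_i$. The divisor
$\Delta_i$ is irreducible: it is the image of the unique Hurwitz
component with one letter fewer in $C_i$ and with product $g_i^{-1}$.
Finally, $\mathcal O(\Delta_i)$ is the norm of $\mathcal O(1)$ from
$D_i$, which is tautological. \qed

\section{Symmetric groups and alternating groups}\label{sec4}

Let $\rho$ be the real permutation representation of $\Sigma_d$, and
$\widetilde{\A}_d\subset\mathrm{Spin}(d)$ the double cover of $\A_d$.
Let $e=\frac12p_1(\rho)\in H^4(\widetilde{\A}_d)$ be the spin
characteristic class. Throughout this section $d$ is large enough for
the following stable values to hold:
$$H^4(\widetilde{\A}_d)=(\Z/24)\,e,\qquad H^4(\A_d)\simeq\Z/12,\qquad
H^4(\Sigma_d)\simeq\Z/12\oplus(\Z/2)^2,$$
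and $H_1(\widetilde{\A}_d)=H_2(\widetilde{\A}_d)=0$. They follow from
the Barratt--Priddy--Quillen theorem and homological stability; see
\cite{Ha}, \cite{EG}.

By \cite{BK}, the ambiguity index of $\A_d$ or $\Sigma_d$ is $1$ or
$2$. It is $2$ exactly when all classes of $O$ split in the double
cover. For $\A_d$ this means that each $g\in O$ has odd order or has
pairwise distinct cycle lengths. For $\Sigma_d$ it means that each
$g\in O$ has odd order or is an odd permutation with pairwise distinct
cycle lengths. Fixed points count as cycles.

\begin{thm}\label{alt}
For every equipment $O$ of $\A_d$, the group $\Pic(H)/\Taut(H)$ has
order $a_{(\A_d,O)}$.
\end{thm}

\proof The class $c_2(\rho\otimes\C)$ lifts to $-2e$, which has order
$12$. So $\Ch(\A_d)=H^4(\A_d)$. This settles the case
$a_{(\A_d,O)}=1$.

Let $a_{(\A_d,O)}=2$, and take $G_1=\widetilde{\A}_d$. The regular
representation of $E=(\Z/2)^3$ has $w_1=w_2=0$, so $E$ embeds in
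$\widetilde{\A}_d$. The restriction of $e$ to $E$ reduces modulo $2$
to $w_4$, the Dickson invariant of degree four, which is not a square.
All Chern classes of $E$ reduce to squares. Hence
$\Ch(\widetilde{\A}_d)$ is the subgroup of index two generated by
$2e$. It remains to show that $e$ vanishes on $g\times H_2(Z)$ for
$g\in O_1$, where $Z=Z(g)$.

Let $K$ be the $3$-skeleton of $BZ$, and $\varepsilon$ the M\"obius
bundle on $S^1$. Over $S^1\times K$ we have
$$\rho=\rho_+\oplus(\varepsilon\otimes\rho_-)\oplus
\bigoplus_{0<\theta<1/2}(L_\theta\otimes V_\theta)_{\mathbb R},$$
where $\rho_\pm$ are the $(\pm1)$-eigenspaces of $g$. The rank of
$\rho_-$ is even. Over $K$ the spin bundle $\rho$ is stably trivial.

We claim that the class of $\rho_-$ in $KO(K)$ is the realification of
a complex class. If the permutation $g$ has odd order, then
$\rho_-=0$. If its cycle lengths are distinct, then $Z$ preserves each
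cycle and acts trivially on $\rho_+$. So
$\rho_-=-\sum(V_\theta)_{\mathbb R}$ up to an even integer, which
proves the claim.

Complex line bundles on $S^1$ are trivial. Hence
$\varepsilon\otimes\rho_-=\rho_-$ in $KO(S^1\times K)$, and $\rho$ is
stably trivial over $S^1\times K$. The class $\frac12p_1$ does not
depend on the spin structure, so $e$ restricts to zero in
$H^4(S^1\times K)=H^3(K)$. This restriction is the image of the
residue of $e$ under the injection $H^3(Z)\to H^3(K)$. So the residue
is zero. \qed

\medskip
For $g\in\Sigma_d$ let $r(g)$ be the number of cycles of even length.
Let $s(g)$ be the largest number of disjoint pairs of cycles of equal
odd length.

\begin{thm}\label{sym}
Let $O$ be an equipment of $\Sigma_d$. The group $\Pic(H)/\Taut(H)$
has order two if $a_{(\Sigma_d,O)}=2$, or if every $g\in O$ satisfies
one of the following conditions:
\begin{itemize}
\item[($i$)] $g$ has odd order;
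\item[($ii$)] $r(g)+s(g)\leq2$;
\item[($iii$)] $g$ is even and has pairwise distinct cycle lengths.
\end{itemize}
In all other cases every line bundle on $H$ is tautological.
\end{thm}

\proof Let $a_{(\Sigma_d,O)}=2$. Take for $G_1$ the preimage in
$\widetilde{\A}_{d+2}$ of $\Sigma_d\subset\A_{d+2}$. It is a maximal
cover of $\Sigma_d$, so it is unambiguous by \cite{BK}. Since
$H^j(\widetilde{\A}_d)=0$ for $j=1,2,3$, the kernel of
$H^4(G_1)\to H^4(\widetilde{\A}_d)$ comes from $H^4(\Z/2)$ and lies in
$\Ch(G_1)$. So $H^4(G_1)/\Ch(G_1)$ has order two and is generated by
$e$. The preceding proof, applied to the representation of degree
$d+2$, shows that $e\in N_{(G_1,O_1)}$.

Now let $a_{(\Sigma_d,O)}=1$. The group $\Ch(\Sigma_d)$ maps onto
$H^4(\A_d)$, and $c_1(\mathrm{sgn})^2$ is a non-zero element of the
kernel. So $\Ch(\Sigma_d)$ has index at most two in $H^4(\Sigma_d)$.
Regard $w_3=w_3(\rho)$ as a homomorphism $H_3(\Sigma_d)\to\Q/\Z$. It
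is non-zero on the torus defined by three disjoint transpositions, so
it does not lie in $\Ch(\Sigma_d)$. Thus we must show that $w_3$
vanishes on $g\times H_2(Z(g))$ exactly in cases ($i$)--($iii$).

The group $Z(g)$ is a product of wreath products $(\Z/k)\wr\Sigma_l$.
It is a complex reflection group, so its field of invariants is
rational and $B_0(Z(g))=0$. Hence $H_2(Z(g))$ is generated by tori,
and it suffices to evaluate $w_3$ on the $3$-tori defined by commuting
triples $(g,g',g'')$. Let $x,y,z$ be the dual basis of
$H^1(\Z^3,\Z/2)$; the cohomology ring is the exterior algebra on it.
Each orbit of $\Z^3$ on the $d$ points contributes the factor
$\prod_{u\in U}(1+u)$ to the total Stiefel--Whitney class $w$, where
$U$ is the space of real characters trivial on its stabilizer. Write
$r=r(g)$ and $s=s(g)$.

In case ($i$), the classes in $g\times H_2(Z(g))$ have odd order.
Consider case ($ii$). If an orbit consists of $l$ cycles of $g$, then
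$\dim U\leq l$ when their length is even, and $\dim U\leq[l/2]$ when
it is odd. So $w$ has degree at most $r+s\leq2$. In case ($iii$) we
have $w=\prod_{j=1}^r(1+x+u_j)$ with $u_j\in\langle y,z\rangle$. Then
$w_3=(r-2)x\sum_{j<k}u_ju_k=0$, since $r$ is even.

If none of ($i$)--($iii$) holds, we are in one of the four cases
below. A {\it swap} is an involution in $Z(g)$ which exchanges two
cycles and fixes all other points. Cycles are called even or odd
according to their length.
\begin{itemize}
\item $r\geq3$ is odd. Take for $g',g''$ two even cycles of $g$. Then
$w=(1+x)(1+x+y)(1+x+z)$.
\item $r=1$ and $s\geq2$. Take two disjoint swaps of odd cycles. Then
$w=(1+x)(1+y)(1+z)$.
\item $r\geq2$ is even and $s\geq1$. Take an even cycle and a swap of
odd cycles. Then $w=(1+x)(1+x+y)(1+z)$.
\item $r\geq4$ is even and two even cycles have equal length. Take a
third even cycle and the swap of these two. Then
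$w=(1+x)(1+x+y)(1+xz)$.
\end{itemize}
In each case $w_3=xyz\neq0$. \qed

\section{Examples with non-tautological line bundles}\label{sec5}

\subsection{Coverings branched in $3$-cycles}
Let $O\subset\A_d$ be the class of $3$-cycles, with $d$ large. Lift it
to the class of elements of order three in $\widetilde{\A}_d$. The
centralizer is $\Z/3\times\widetilde{\A}_{d-3}$, which has $H_1=\Z/3$
and $H_2=0$. Corollary \ref{perfect} gives an exact sequence
$$0\to\Z/3\to\Pic(H)\to\Z/24\to0.$$
So there are $72$ line bundles on $H$, and $36$ of them are
tautological.

\subsection{The Monster}
Let $G$ be the Monster, and let $O$ consist of elements of order prime
to $6$. Since $H_2(G)=0$, we have $a_{(G,O)}=1$. By \cite{JF}, the
moonshine anomaly $\omega\in H^4(G)$ has order $24$ and is not the
second Chern class of a representation. As $G$ is perfect, $c_2$ is
additive, so $\omega\notin\Ch(G)$. The class $g\times y$ is killed by
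the order of $g$, so $\omega\in N_{(G,O)}$. Thus $\omega$ gives
non-tautological line bundles on $H$.

\subsection{Groups with trivial Bogomolov multiplier}
For every odd prime $p$ there are groups $G$ with $B_0(G)=0$ and
$H^3_{nr}(G)\neq0$, of order $p^{12}$ \cite{Pe2} and of order $p^9$
\cite{HKY}. Let $O=G\setminus\{1\}$ and let all $\tau_i$ be large. By
\cite{BK}, every non-empty Hurwitz space of $G$-coverings of $\PP^1$
of type $\tau$ is irreducible, as it would be if $\C(W)^G$ were
rational. By Corollary \ref{cor1} and Theorem \ref{stack}, it carries
a non-tautological line bundle, which would be impossible if
$\C(W)^G$ were stably rational.

\end{document}
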